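\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand{\bbox}{\hfill\quad\rule{4pt}{8pt}\medbreak}
\newcommand{\dd}{\hbox{-}}
\newcommand{\LL}{,\ldots,}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\Step}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent\ignorespaces}
\newtheorem{thm}{}[section]

\title{Colouring graphs with no odd hole:\\ removing an exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the strong perfect graph theorem, a graph whose chromatic number exceeds its clique number
$\omega$ has an odd hole or an odd antihole. How large must the chromatic number be to force an
odd hole? The best bound so far, due to Scott and Seymour, is doubly exponential in $\omega$.

We prove that every graph with no odd hole has chromatic number at most $6^{\omega^2}$, and
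fractional chromatic number $2^{O(\omega\log\omega)}$. If all its holes have length four, then its
chromatic number is $2^{O(\omega\log^2\omega)}$.
\end{abstract}

\section{Introduction}

Let us first fix some terminology. Graphs are finite, with no loops or parallel edges. A {\em hole}
is an induced cycle with at least four vertices, and an {\em antihole} is an induced subgraph whose
complement is such a cycle; either is {\em odd} if it has an odd number of vertices. We write
$\chi(G)$ for the chromatic number of $G$, and $\omega(G)$ for the size of its largest clique.
If these two numbers agree for every induced subgraph, $G$ is {\em perfect}. Our starting point is the
strong perfect graph theorem of Chudnovsky, Robertson, Seymour and Thomas~\cite{CRST}:

\begin{thm}\label{spgt}
A graph is perfect if and only if it has no odd hole and no odd antihole.
\end{thm}

So a graph with $\chi(G)>\omega(G)$ contains one of two things. Gy\'arf\'as~\cite{Gyarfas}
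conjectured that this conclusion can be strengthened when $\chi(G)$ is large enough in terms of
$\omega(G)$: the antiholes are not needed, and there must be an odd hole. When $\omega(G)=3$, it is enough that
$\chi(G)>4$~\cite{K4}. The general case was proved by Scott and Seymour~\cite{SS}:

\begin{thm}\label{ss}
If $G$ has no odd hole, then $\chi(G)\le 2^{2^{\omega(G)+2}}$.
\end{thm}

This is thought to be very far from the truth. Ho\`ang and McDiarmid~\cite{HM} conjectured that if
$G$ has an edge and no odd hole, then $V(G)$ is the union of two sets neither of which includes a
largest clique; and that would imply $\chi(G)\le 2^{\omega(G)-1}$. No example is known to rule out a
polynomial bound. Much better bounds than \ref{ss} have been proved when further induced subgraphs
are excluded (see \cite{HSWY} and its references). But for the whole class, as far as we know, nothing
better than a doubly exponential bound has been available; see \cite{survey}, and \cite{HZC} for a
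recent statement of the problem. Our main result is the following.

\begin{thm}\label{main}
Let $G$ be a graph with no odd hole, and with clique number $\omega\ge 1$. Then
\[\chi(G)\le 4^{\omega-1}(\omega!)^3\,6^{\binom{\omega}{2}}\le 6^{\omega^2}.\]
\end{thm}

One would like to replace $\omega^2$ in the exponent by $O(\omega)$. We have not been able to do
that, and the Ho\`ang--McDiarmid conjecture remains open. But we can come within logarithmic factors
of the desired exponent in two ways. The first is to colour fractionally. The {\em fractional
chromatic number} $\chi^*(G)$ is the least $r$ such that some random stable set of $G$ contains each
vertex with probability at least $1/r$.

\begin{thm}\label{frac}
Let $G$ be a graph with no odd hole, and with clique number $\omega\ge 1$. Then
$\chi^*(G)\le 72^{\omega-1}(\omega!)^6$. In particular, $G$ has a stable set of size at least
$|V(G)|/2^{O(\omega\log\omega)}$.
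\end{thm}

The second is to exclude long even holes as well. A graph is {\em short-holed} if all its holes have
length four. These graphs were studied by Sivaraman~\cite{Sivaraman}. Scott and
Seymour~\cite[12.13]{survey} report the bound $10^{20}2^{\omega^2}$ for them, and ask whether there is
a singly exponential one. We prove:

\begin{thm}\label{short}
Let $G$ be short-holed, with clique number $\omega\ge 1$. Then
$\chi(G)\le 2^{3\omega(\log_2\omega)^2}$.
\end{thm}

Where does the second exponential in \ref{ss} come from, and how do we avoid it? The proof
in~\cite{SS} classifies vertices by their distance from a root, and splits each level $B$ into sets of
smaller clique number. To do so it first colours the previous level $A$ properly, using induction on
$\omega$. So the inductive bound is paid twice, and is squared at each step. We keep the levels, and we
also borrow from~\cite{SS} the idea of recording the parities of paths in a cograph. What is new is that
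we never colour $A$. We arrange that all induced paths with ends in $A$ and with nonempty interior in
$B$ are even, and then take distance levels {\em inside $A$}. It turns out that these induce
levels of $B$, in such a way that every clique we care about lies in at most two consecutive ones.
For each component of one of these levels of $B$, the relevant part of $A$ splits into three sets of smaller
clique number. Thus we can lower the clique number of $A$ by one at a cost of a factor of six, and we
repeat until $A$ is stable.

Here is the plan of the paper. Section 2 contains two lemmas about parities of paths. Section 3
carries out the induction just described, and is the heart of the proof. Sections 4 and 5 reduce the
general problem to the situation of section 3, and complete the proof of \ref{main}. We prove
\ref{frac} in section 6 and \ref{short} in section 7, and section 8 comments on the gap that remains.

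\section{Parity in a levelling}

We need a few more definitions. As in~\cite{CRST}, {\em path} always means ``induced path'', and
$G|X$ is the subgraph induced on $X$. We write $\omega(X)$ for $\omega(G|X)$, call $X$ {\em connected}
if $G|X$ is non-null and connected, and speak of the {\em components} of $X$. A path is odd or even
according to its number of edges. Disjoint sets $A,B$ are {\em complete} to each other if all edges between
them are present, and {\em anticomplete} if none are. We say $A$ {\em covers} $B$ if they are disjoint
and each vertex of $B$ has a neighbour in $A$. The set of neighbours of $v$ in $A$ is $N_A(v)$.
A {\em link through $B$} is a path of length at least two with interior in $B$ and ends not in $B$.

A {\em cograph} is a graph with no path of length three. Two vertices $u,v$ are {\em twins} if they
have the same neighbours outside $\{u,v\}$. We use two standard facts~\cite{CLS}: a cograph with more
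than one vertex has a pair of twins, and its vertex set can be partitioned into two nonempty sets that
are complete or anticomplete to each other.

The first lemma is in the spirit of the work of Burlet and Uhry~\cite{BU} on parity graphs. It takes
the place of the ``parent rule'' of~\cite{SS}.

\begin{thm}\label{five}
Let $q_1\LL q_5$ be vertices of a connected graph $M$, not necessarily distinct. Suppose that for all
distinct $i,j$, all paths between $q_i$ and $q_j$ have the same parity $\pi_{ij}\in\{0,1\}$. Then there
are distinct $i,j$ such that $\pi_{ih}+\pi_{jh}$ has the same parity for all three values of $h$
different from $i,j$.
\end{thm}
\Proof
Take a counterexample with $|V(M)|$ minimum, and call $q_1\LL q_5$ the {\em terminals}. If $q_i,q_j$ are
equal, or are twins and the terminals are distinct, then $\pi_{ih}=\pi_{jh}$ for all $h\ne i,j$. So the terminals
are distinct and no two are twins. Every vertex that is not a cutvertex is a terminal, since
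otherwise we could delete it.

Suppose that some vertex has degree one. It is a terminal, say $q_1$. Delete it, and use its neighbour
as the first terminal instead. This changes each of $\pi_{12}\LL\pi_{15}$ and none of the other
parities, and so gives a smaller counterexample. Hence every vertex has degree at least two.

If $M$ has a cutvertex, then it has two end-blocks, each with at least three vertices. All their vertices
other than their cutvertices are terminals. So one of them has at most two such vertices, and is a
triangle; but then two terminals are twins. Thus $M$ has no cutvertex, and its vertices are the five
terminals. Since it has no twins it is not a cograph, and so it has a path of length three. The ends of
this path have degree at least two, and so they are both adjacent to the fifth vertex. But then they are
joined by paths of both parities, a contradiction. This proves \ref{five}.\bbox

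A {\em levelling} is a sequence $(L_0\LL L_k)$ of disjoint nonempty sets of vertices, with $|L_0|=1$,
such that for $1\le i\le k$, $L_{i-1}$ covers $L_i$, and $L_i$ is anticomplete to
$L_0\cup\cdots\cup L_{i-2}$. A {\em base} for it is a connected set $C$, disjoint from all the $L_i$,
that covers $L_k$ and is anticomplete to $L_0\cup\cdots\cup L_{k-1}$.

Suppose that $G$ has no odd hole, and $(L_0\LL L_k)$ is a levelling with base $C$. Let $u,v\in L_k$ be
distinct and nonadjacent. They are joined by a link through $C$, and by a link through
$L_0\cup\cdots\cup L_{k-1}$, and the union of any link of the first kind with any of the second is a
hole. So all these links have the same parity. We define $\pi(u,v)=1$ if they are odd, and $\pi(u,v)=0$
if they are even. For adjacent $u,v\in L_k$ we define $\pi(u,v)=1$.

\begin{thm}\label{parents}
Let $G$ have no odd hole, and let $(L_0\LL L_k)$ be a levelling with base $C$, where $k\ge 1$. Let
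$S\subseteq L_{k-1}$ be minimal such that $S$ covers $L_k$. Then $G|S$ is perfect, and there is a graph
$J$ with vertex set $S$, with the following properties:
\begin{enumerate}
\item if $p,q\in S$ and $u,v\in L_k$, where $u$ is adjacent to $p$ and not to $q$, and $v$ is adjacent
to $q$ and not to $p$, then $pq\in E(J)$ if and only if $\pi(u,v)=1$;
\item a link through $L_k$ with ends $p,q\in S$ is odd if and only if $pq\in E(J)$; and
\item for each $s\in S$, the set of neighbours of $s$ in $J$ induces a cograph in $J$, and so does its
complement in $S$.
\end{enumerate}
\end{thm}
\Proof
We may assume that $|S|\ge 2$, and so $k\ge 2$. Let $T=L_0\cup\cdots\cup L_{k-2}$, and $M=G|(T\cup S)$.
Then $T$ is connected, covers $S$, and is anticomplete to $L_k$. From the minimality of $S$, for each
$p\in S$ there exists $y_p\in L_k$ whose only neighbour in $M$ is $p$.

\Step{1}{Let $P$ be a path of $M$ with distinct ends $p,q$, and let $u,v\in L_k$, where $p$ is the only
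neighbour of $u$ in $P$, and $q$ is the only neighbour of $v$ in $P$. Then $P$ has parity $\pi(u,v)$.}
If $u,v$ are adjacent, then adding them to $P$ makes a hole, and so $P$ is odd. If not, then adding them
to $P$ makes a link through $L_0\cup\cdots\cup L_{k-1}$, with two more edges than $P$. This proves (1).

\medskip
By (1), all paths of $M$ between distinct $p,q\in S$ have parity $\pi(y_p,y_q)$. Let $pq\in E(J)$ if
they are odd. One of these paths, $Q$ say, has interior in $T$. The first statement follows by applying
(1) to $Q$. The second follows since the union of $Q$ with a link between $p,q$ through $L_k$ is a hole.

Suppose that $q_1\dd q_2\dd q_3\dd q_4$ is a path of $J$, and $q_5\in S$ is a fifth vertex, adjacent in $J$ to all
or none of $q_1\LL q_4$. Let us apply \ref{five} to $M$, and let $i,j$ be as given there. If $j=5$, then
$q_i$ has degree zero or three in the path; and if $i,j\le 4$, then (taking $h=5$) we see that $q_i,q_j$
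are twins in the path. Both are impossible. This proves the third statement, since $s$ itself is isolated in
the second of the two subgraphs.

Finally, if $a_1\LL a_n$ are the vertices of an antihole in order, with $n\ge 5$, then
$a_1\dd a_4\dd a_2$ and $a_1\dd a_3\dd a_n\dd a_2$ are paths of different parity. So $G|S$ has no odd
antihole, and it is perfect by \ref{spgt}. This proves \ref{parents}.\bbox

\section{Even covers}

Let us say $A$ is an {\em even cover} of $B$ if $A$ covers $B$, and every link through $B$ with ends in
$A$ is even. (This is half of the definition of a balanced pair in~\cite{CRST}.) A set $X$ disjoint from $A$ is
{\em $A$-tame} if every nonempty clique included in $X$ has a common neighbour in $A$. Such a set
includes no largest clique of $G$, and our goal is to partition $B$ into a small number of $A$-tame sets.

An {\em $A$-obstacle} is a nonempty clique, disjoint from $A$, that has no common neighbour in $A$ and is
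minimal with this property. So $X$ is $A$-tame if and only if it includes no $A$-obstacle.

\begin{thm}\label{witness}
Let $A$ be an even cover of $B$, let $K\subseteq B$ be an $A$-obstacle, and let $v\in K$. Then some
$a\in A$ is adjacent to every vertex in $K\setminus\{v\}$ and to every vertex in $N_A(v)$. In
particular, if $A$ is stable then $B$ is $A$-tame.
\end{thm}
\Proof
Since $A$ covers $B$ it follows that $|K|\ge 2$. From the minimality of $K$, some $a\in A$ is adjacent
to every vertex in $K\setminus\{v\}$, and hence not to $v$. Let $y\in N_A(v)$; then $y$ has a
nonneighbour $u\in K$. Since $y\dd v\dd u\dd a$ is not an odd link, $y$ is adjacent to $a$. This proves
\ref{witness}.\bbox

The next lemma is what will lower the clique number of the cover.

\begin{thm}\label{three}
Let $G$ have no odd hole, and let $(L_0\LL L_k)$ be a levelling with base $C$, where $k\ge 1$. Suppose that
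every link through $C$ with ends in $L_k$ is even. Then $L_k$ is the union of three sets, each with clique
number less than $\omega(L_{k-1}\cup L_k)$.
\end{thm}
\Proof
Let $S,J$ be as in \ref{parents}, and for each $p\in S$ let $y_p\in L_k$ be a vertex whose only neighbour
in $S$ is $p$. By hypothesis, $\pi(u,v)=1$ only when $u,v$ are adjacent, and so \ref{parents}.1 tells us
the following.

\Step{1}{If $p,q\in S$ and $u,v\in L_k$, where $u$ is adjacent to $p$ and not to $q$, and $v$ is adjacent
to $q$ and not to $p$, then $uv\in E(G)$ if and only if $pq\in E(J)$.}
In particular, suppose that $K\subseteq L_k$ is a clique and $Q\subseteq S$ is minimal covering $K$. Each
vertex of $Q$ is the only neighbour in $Q$ of some vertex of $K$, and so $Q$ is a clique of $J$.

Choose $s\in S$, and let $S_0$ consist of $s$ and the vertices nonadjacent to $s$ in $J$. Then $J|S_0$ is a
cograph, by \ref{parents}.3. Let $R$ be a maximal stable set of $J|S_0$. Let $Y_1$ be the set of vertices
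in $L_k$ with a neighbour in $R$; let $Y_2$ be the set of those with a neighbour in $S_0$ and none in $R$;
and let $Y_3$ be the set of those with no neighbour in $S_0$. It suffices to show that every nonempty
clique $K$ included in one of these sets has a common neighbour in $L_{k-1}\cup L_k$.

If $K\subseteq Y_1$, choose $Q\subseteq R$ minimal covering $K$. Then $Q$ is both a clique and a stable set
of $J$, so it has just one vertex, which is a common neighbour of $K$.

If $K\subseteq Y_2$, choose $Q\subseteq S_0$ minimal covering $K$. Then $Q$ is a clique of $J$, disjoint
from $R$. We claim that some $r\in R$ is adjacent in $J$ to every vertex of $Q$. For choose $r\in R$ with as
many $J$-neighbours in $Q$ as possible, and suppose that $q\in Q$ is not one of them. From the maximality of
$R$, $q$ has a $J$-neighbour $r'\in R$; and from the choice of $r$, some $q'\in Q$ is adjacent in $J$ to $r$
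and not to $r'$. But then $r\dd q'\dd q\dd r'$ is a path of the cograph $J|S_0$, which is impossible. So $r$
is as claimed. Now each $u\in K$ is adjacent to some $q\in Q$ and not to $r$, and so it is adjacent to $y_r$, by
(1).

If $K\subseteq Y_3$, then each $u\in K$ is adjacent to some $J$-neighbour of $s$ and not to $s$, and so it is
adjacent to $y_s$, by (1). This proves \ref{three}.\bbox

Now we come to the main result of this section.

\begin{thm}\label{evencover}
Let $G$ have no odd hole, and let $A$ be an even cover of $B$, with $\omega(A)\le t$, where $t\ge 1$. Then
$B$ is the union of $6^{t-1}$ $A$-tame sets.
\end{thm}
\Proof
We use induction on $t$. The case $t=1$ is \ref{witness}, so let $t\ge 2$. Choose a root in each component
of $A$, and for $y\in A$ let $\ell(y)$ be the distance in $G|A$ from $y$ to the root of its component. For
$v\in B$ define
\[\lambda(v)=\min\{\ell(y):y\in N_A(v)\},\]
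and for $k\ge 0$ let $B_k=\{v\in B:\lambda(v)=k\}$.

\Step{1}{If $K\subseteq B$ is an $A$-obstacle and $u,v\in K$, then $|\lambda(u)-\lambda(v)|\le 1$.}
We may assume that $u\ne v$. By \ref{witness}, some $a\in A$ is adjacent to $u$ and to every vertex in
$N_A(v)$. Hence $\lambda(u)\le\ell(a)\le\lambda(v)+1$, and (1) follows from the symmetry.

\Step{2}{For $k\ge 0$, every component $C$ of $B_k$ is the union of $3\cdot 6^{t-2}$ $A$-tame sets.}
If $k=0$ then the set of roots is a stable even cover of $C$, and the claim follows from \ref{witness}. So
let $k\ge 1$. Let $Y$ be the set of all $y\in A$ with $\ell(y)=k$ that have a neighbour in $C$. Then $Y$
covers $C$. Let $D$ be a component of $A$ that meets $Y$. For $0\le i<k$ let
$L_i=\{y\in D:\ell(y)=i\}$, and let $L_k=D\cap Y$. Then $(L_0\LL L_k)$ is a levelling. From the definition
of $\lambda$, $C$ is anticomplete to $L_0\cup\cdots\cup L_{k-1}$, and so $C$ is a base for it. By
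\ref{three}, $D\cap Y$ is the union of three sets with clique number at most $t-1$.

Since the components of $A$ are pairwise anticomplete, it follows that $Y$ is the union of three sets
$Y_1,Y_2,Y_3$ with clique number at most $t-1$. Let $C_i$ be the set of vertices in $C$ with a neighbour in
$Y_i$. Then $C=C_1\cup C_2\cup C_3$, and $Y_i$ is an even cover of $C_i$. By the inductive hypothesis, each
$C_i$ is the union of $6^{t-2}$ sets that are $Y_i$-tame, and hence $A$-tame. This proves (2).

\medskip
For each $k$ and each component $C$ of $B_k$, let the sets given by (2) be $X_{C,i}$
$(1\le i\le 3\cdot 6^{t-2})$. For each $i$, let $X_i$ be the union of the sets $X_{C,i}$ over all even $k$ and
all components $C$ of $B_k$, and define $X_i'$ similarly using odd $k$. By (1), an $A$-obstacle included in $X_i$ or
$X_i'$ would be a subset of one $B_k$, and hence of one of the sets $X_{C,i}$, which is impossible. So these
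$6^{t-1}$ sets are $A$-tame, and their union is $B$. This proves \ref{evencover}.\bbox

\section{Colouring with a cograph}

One level of a levelling need not be an even cover of the next, and we must deal with the odd links. For this
we use a variant of the lemma in~\cite[section 3]{SS}. That lemma uses two colours and splits only the largest
cliques. We need to control all cliques, and can afford more colours.

\begin{thm}\label{cograph}
Let $G$ be a graph, let $B\subseteq V(G)$, and let $J$ be a cograph. For each $v\in B$ let $I(v)$ be a nonempty
stable set of $J$. Suppose that:
\begin{itemize}
\item if $u,v\in B$ are adjacent, and $i\in I(u)\setminus I(v)$ and $j\in I(v)\setminus I(u)$, then
$ij\in E(J)$; and
\item if $u\dd v\dd x$ is a path of $G|B$, and $i\in I(u)\setminus(I(v)\cup I(x))$ and
$j\in I(x)\setminus(I(u)\cup I(v))$, then $ij\notin E(J)$.
\end{itemize}
Then $B$ is the union of $\omega(B)$ sets, such that for every nonempty clique $K$ included in one of them, the
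sets $I(v)$ $(v\in K)$ have a common member.
\end{thm}
\Proof
Let $H$ be the graph with vertex set $B$ in which $u,v$ are adjacent if they are adjacent in $G$ and
$I(u)\cap I(v)=\emptyset$. In that case $I(u)$ is complete to $I(v)$ in $J$, by the first hypothesis.

\Step{1}{$\chi(H)=\omega(H)$.}
We use induction on $|V(J)|$. If $|V(J)|\le 1$ then $H$ has no edges. Otherwise, partition $V(J)$ into nonempty
sets $V_1,V_2$, complete or anticomplete to each other in $J$. Let $B_i=\{v\in B:I(v)\subseteq V_i\}$ for
$i=1,2$. The inductive hypothesis applies to each subset of $B_i$, and so every component of $H|B_i$ has chromatic
number equal to its clique number.

Suppose that $V_1$ is anticomplete to $V_2$. For each edge $uv$ of $H$, $I(u)\cup I(v)$ is connected in $J$,
and so $u,v$ belong to the same one of $B_1,B_2$. The claim follows.

Now suppose that $V_1$ is complete to $V_2$. Since each $I(v)$ is stable, $B=B_1\cup B_2$; and all edges of $G$
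between $B_1$ and $B_2$ are edges of $H$. If $uv$ is an edge of $H|B_1$, and $x\in B_2$ is adjacent to $v$, then
$x$ is adjacent to $u$; for otherwise the path $u\dd v\dd x$ violates the second hypothesis. The same holds with
$B_1,B_2$ exchanged. Hence every component of $H|B_1$ is complete or anticomplete to every component of $H|B_2$.
When two such components are complete, their clique numbers sum to at most $\omega(H)$. So we may colour each
component optimally, using an initial segment of $\{1\LL\omega(H)\}$ for those of $H|B_1$, and a final segment
for those of $H|B_2$. This proves (1).

\medskip
By (1), $B$ is the union of $\omega(B)$ stable sets of $H$. Let $K$ be a nonempty clique of $G$ included in one
of them. For $i\in V(J)$ let $K_i=\{v\in K:i\in I(v)\}$, and choose $i$ with $|K_i|$ maximum. Suppose that there
exists $v\in K\setminus K_i$, and choose $u\in K_i$. Since $uv\notin E(H)$, there exists $j\in I(u)\cap I(v)$.
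From the choice of $i$, there exists $u'\in K_i\setminus K_j$. The first hypothesis, applied to $u',v$, shows that
$ij\in E(J)$; and this is impossible since $i,j\in I(u)$. So $K_i=K$. This proves \ref{cograph}.\bbox

\section{Finding even covers}

We apply \ref{cograph} twice, at consecutive levels, to prove the following.

\begin{thm}\label{reduce}
Let $G$ have no odd hole, and let $\omega(G)\le w$. Let $(L_0\LL L_k)$ be a levelling with base $C$, such that $L_k$
covers $C$. Then $C$ is the union of at most $2w^3$ sets $B$, for each of which there are disjoint sets
$B_1\LL B_m$ with union $B$, and sets $A_1\LL A_m\subseteq L_k$, such that:
\begin{itemize}
\item $A_i$ is an even cover of $B_i$, for $1\le i\le m$; and
\item if $X_i\subseteq B_i$ is $A_i$-tame for $1\le i\le m$, then $X_1\cup\cdots\cup X_m$ is $L_k$-tame.
\end{itemize}
\end{thm}
\Proof
If $k=0$ we may take $B=B_1=C$ and $A_1=L_0$. So let $k\ge 1$, and let $S,J$ be as in \ref{parents}. Since $G|S$ is
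perfect, \ref{parents}.3 implies that $S$ is the union of at most $2w$ sets $R$, each stable in $G$ and inducing a
cograph in $J$.

Let $R$ be one of these sets. For each $y\in L_k$ with a neighbour in $R$, let $I(y)=N_R(y)$. By \ref{parents}.2,
applied to links of length two, three and four respectively, each $I(y)$ is stable in $J$, and the two hypotheses of
\ref{cograph} hold for the cograph $J|R$. Applying \ref{cograph} for each $R$, we deduce that $L_k$ is the union
of at most $2w^2$ sets $A$ with the following property: one of the sets $R$ covers $A$, and every two adjacent
vertices of $A$ have a common neighbour in $R$.

Fix such a pair $A,R$, and let $C'$ be the set of vertices in $C$ with a neighbour in $A$. It suffices to show that
$C'$ is the union of at most $w$ sets $B$ as in the theorem. Say $y,z\in A$ are {\em opposed} if $I(y),I(z)$ are
disjoint and complete to each other in $J$.

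\Step{1}{Distinct nonadjacent $y,z\in A$ are opposed if and only if $\pi(y,z)=1$. Moreover, if $I(y),I(z)$ are
disjoint and $J$ has an edge between them, then $y,z$ are opposed.}
If $I(y)$ meets $I(z)$, then $y,z$ are not opposed, and they are joined by a link of length two through $L_{k-1}$, so
$\pi(y,z)=0$. If $I(y),I(z)$ are disjoint, then by \ref{parents}.1 they are complete in $J$ when $\pi(y,z)=1$, and
anticomplete in $J$ when $\pi(y,z)=0$. This proves (1).

\Step{2}{If $y,y',z\in A$, and $I(y)$ meets $I(y')$, and $y,z$ are opposed, then $y',z$ are opposed.}
Let $p\in I(y)\cap I(y')$. Then $p$ is adjacent in $J$ to every vertex of $I(z)$. Since $I(y')$ is stable in $J$ and
contains $p$, it is disjoint from $I(z)$. Now the claim follows from (1). This proves (2).

\medskip
Let $A_1\LL A_m$ be the classes of the equivalence relation on $A$ generated by having a common neighbour in $R$.
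They are pairwise anticomplete in $G$, from the choice of $A$. By (2), whether two vertices are opposed depends only
on their classes; and since no vertex is opposed to itself, no two vertices of the same class are opposed. Let $J'$ be
the graph with vertex set $\{1\LL m\}$ in which $i,j$ are adjacent if the vertices of $A_i$ are opposed to those of
$A_j$. For each $i$ choose $p_i\in R$ with a neighbour in $A_i$. These vertices are distinct, and by (1),
$ij\in E(J')$ if and only if $p_ip_j\in E(J)$. So $J'$ is a cograph. Also (1) implies:

\Step{3}{A link through $C$ with one end in $A_i$ and the other in $A_j$ is odd if and only if $ij\in E(J')$. In
particular it is even if $i=j$.}
For $v\in C'$, let $I'(v)$ be the set of all $i$ such that $v$ has a neighbour in $A_i$. By (3), again applied to links
of length two, three and four, each $I'(v)$ is stable in $J'$ and the two hypotheses of \ref{cograph} hold. So $C'$ is
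the union of at most $w$ sets $B$ such that every nonempty clique included in $B$ is covered by one of $A_1\LL A_m$. Fix
such a set $B$, and partition it into sets $B_1\LL B_m$ (possibly empty) such that $A_i$ covers $B_i$ for each $i$. By
(3), $A_i$ is an even cover of $B_i$.

\Step{4}{Every $A$-obstacle $K\subseteq B$ is a subset of one of $B_1\LL B_m$.}
Choose $i$ such that $A_i$ covers $K$, and let $v\in K$. We shall show that $I'(v)=\{i\}$. Since $|K|\ge 2$, some
$a\in A$ is adjacent to every vertex of $K\setminus\{v\}$ and not to $v$; let $a\in A_h$ say.

Let $j\in I'(v)$, and let $y\in A_j$ be adjacent to $v$. Then $y$ has a nonneighbour $u\in K$. If $j\ne h$ then
$y\dd v\dd u\dd a$ is an odd link, and so $jh\in E(J')$ by (3). Thus every member of $I'(v)$ is equal or adjacent in $J'$
to $h$. This applies to $i$ in particular; but $i,h$ both belong to the stable set $I'(x)$ for any
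$x\in K\setminus\{v\}$, and so $h=i$. Since $I'(v)$ is stable and contains $i$, it follows that $I'(v)=\{i\}$. Hence
$v\in B_i$. This proves (4).

\medskip
Let $X_i\subseteq B_i$ be $A_i$-tame for each $i$. By (4), an $A$-obstacle included in $X_1\cup\cdots\cup X_m$ would
be a subset of some $X_i$, which is impossible. So this union is $A$-tame, and hence $L_k$-tame. This proves
\ref{reduce}.\bbox

Let $G$ be a graph, and choose a root in each of its components. For $k\ge 1$, a {\em piece of depth $k$} is a
component $C$ of the set of vertices at distance exactly $k$ from their root. Let $A(C)$ be the set of vertices at
distance $k-1$ from the root that have a neighbour in $C$. Then $A(C)$ covers $C$. Moreover, $C$ is a base for the
levelling whose last term is $A(C)$, and whose other terms are the sets of vertices at distance $0\LL k-2$ from the root of
the component containing $C$. We shall use the next observation three times.

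\begin{thm}\label{pieces}
Let $\omega(G)\le w$, where $w\ge 2$, and for each piece $C$ let $X_C\subseteq C$ be $A(C)$-tame. Then the union of
the sets $X_C$ over all pieces of odd depth has clique number less than $w$. So does the union over all pieces of even
depth, together with the roots.
\end{thm}
\Proof
Each $X_C$ has clique number less than $w$, and so does each root; and in each of the two unions these sets are pairwise
anticomplete. This proves \ref{pieces}.\bbox

\noindent{\bf Proof of \ref{main}.}\ \
Let $G$ have no odd hole, and let $\omega(G)\le w$, where $w\ge 2$. Let $C$ be a piece, and let $B$ be one of the sets
given by \ref{reduce}, with $A_1\LL A_m$ and $B_1\LL B_m$ as stated there. By \ref{evencover}, each $B_i$ is the union
of $6^{w-1}$ $A_i$-tame sets, and therefore $B$ is the union of $6^{w-1}$ $A(C)$-tame sets. So $C$ is the union of
$2w^3 6^{w-1}$ $A(C)$-tame sets. By \ref{pieces}, $V(G)$ is the union of $4w^3 6^{w-1}$ sets, each with clique number
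less than $w$. By induction on $\omega$, every graph with no odd hole and with clique number at most $\omega$ has chromatic number at
most
\[\prod_{w=2}^{\omega}4w^3 6^{w-1}=4^{\omega-1}(\omega!)^3\,6^{\binom{\omega}{2}}.\]
Since $4w^3\le 6^w$ for all $w\ge 2$, this is at most $\prod_{w=2}^{\omega}6^{2w-1}=6^{\omega^2-1}$. This proves
\ref{main}.\bbox

\section{Fractional colouring}

The only exponential cost in that proof was \ref{evencover}. For fractional colouring we can avoid it, because of the
following application of \ref{spgt}.

\begin{thm}\label{perfectcover}
Let $G$ have no odd hole, and let $C$ be a connected set that covers $A$. Suppose that every link through $C$ with ends in
$A$ is even, and that $N_A(v)$ is stable for every $v\in C$. Then $G|A$ is perfect.
\end{thm}
\Proof
If not, then by \ref{spgt}, $G|A$ has an antihole with vertices $a_1\LL a_n$ in order, where $n\ge 7$. Consecutive
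vertices of it are nonadjacent, and are joined by a link through $C$. Among all links through $C$ that join two consecutive
vertices, let $P$ be a shortest; we may assume its ends are $a_1,a_2$. Now $P$ is even and $a_1\dd a_3\dd a_n\dd a_2$ is
an odd path. Their union is not a hole, and so one of $a_3,a_n$ has a neighbour $v$ in the interior of $P$. From the symmetry
we may assume it is $a_3$. Since $a_1,a_3$ are adjacent and $N_A(v)$ is stable, $v$ is not the neighbour of $a_1$ in $P$.
But then there is a link between $a_3$ and $a_2$ whose interior is a proper subset of the interior of $P$, a contradiction.
This proves \ref{perfectcover}.\bbox

To arrange the last hypothesis of \ref{perfectcover}, we sample at a random scale, as in the isolation argument of Valiant
and Vazirani~\cite{VV}. The number of scales is logarithmic in $\chi(G)$, and by \ref{main} this is polynomial in the
clique number.

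\begin{thm}\label{randomtame}
Let $G$ have no odd hole, let $\omega(G)\le w$, and let $A$ be an even cover of $B$. Then there is a random $A$-tame subset
of $B$ that contains each vertex of $B$ with probability at least $1/(18w^3)$.
\end{thm}
\Proof
By \ref{main} we may colour $G|A$ properly with fewer than $2^{3w^2}$ colours. Choose $j\in\{1\LL 3w^2\}$ uniformly at
random, and then {\em keep} each colour independently with probability $p=2^{-j}$. Let $A'$ be the set of vertices in $A$
whose colour is kept, and let $B'$ be the set of all $v\in B$ such that exactly one kept colour appears on $N_A(v)$.

Let $v\in B$, and let $s\ge 1$ be the number of colours on $N_A(v)$. With probability $1/(3w^2)$ we have
$2^{j-1}\le s<2^j$. Given this, the probability that $v\in B'$ is
\[sp(1-p)^{s-1}\ge\tfrac12(1-p)^{1/p-1}\ge\frac{1}{2e}>\frac16.\]
So $v\in B'$ with probability at least $1/(18w^2)$.

For each component $C$ of $B'$, let $A_C$ be the set of vertices in $A'$ with a neighbour in $C$. Then $A_C$ covers $C$,
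and $G|A_C$ is perfect by \ref{perfectcover}. Partition $A_C$ into $w$ stable sets (possibly empty), choose one of them
uniformly at random, and let $X_C$ be the set of vertices in $C$ with a neighbour in the chosen set. By \ref{witness},
$X_C$ is $A$-tame; and it contains each vertex of $C$ with probability at least $1/w$. The union of the sets $X_C$ satisfies
the theorem. This proves \ref{randomtame}.\bbox

\noindent{\bf Proof of \ref{frac}.}\ \
Let $G$ have no odd hole, and let $\omega(G)\le w$, where $w\ge 2$. For each piece $C$, choose one of the sets $B$ of
\ref{reduce} uniformly at random, apply \ref{randomtame} to each of the corresponding pairs $A_i,B_i$, and let $X_C$ be the
union of the sets obtained. Then $X_C$ is $A(C)$-tame, and contains each vertex of $C$ with probability at least
$1/(36w^6)$. Now let $X$ be one of the two sets of \ref{pieces}, chosen uniformly at random. Then $\omega(X)<w$, and $X$
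contains each vertex of $G$ with probability at least $1/(72w^6)$. Choose a random stable subset of $X$, using induction on
$w$. It follows that $\chi^*(G)\le\prod_{w=2}^{\omega}72w^6$ when $\omega(G)=\omega$. This proves \ref{frac}.\bbox

\section{Short-holed graphs}

When there are no long holes, \ref{evencover} can be improved, because then a connected subset of $B$ that covers part of $A$
can be shrunk to a clique. That step is like the argument for dominating cliques of Bacs\'o and Tuza~\cite{BT}, and the
recurrence that results has the same shape as the one used by Scott, Seymour and Spirkl~\cite{SSS} for graphs with no
five-vertex path.

\begin{thm}\label{shortcover}
Let $G$ be short-holed, with $\omega(G)\le w$, where $w\ge 2$. Let $A$ cover $B$, and suppose that every link through $B$ with
ends in $A$ has length two. Then $B$ is the union of at most $w^{2\log_2 w}$ $A$-tame sets.
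\end{thm}
\Proof
Define $g(1)=1$, and $g(t)=g(t-1)+w\,g(\lfloor t/2\rfloor)$ for $t\ge 2$. Then $g$ is increasing, and so for $2\le t\le w$,
\[g(t)\le 1+(t-1)w\,g(\lfloor t/2\rfloor)\le w^2g(\lfloor t/2\rfloor).\]
Hence $g(w)\le w^{2\log_2w}$. We prove by induction on $t$ that if $\omega(A)\le t$ then $B$ is the union of $g(t)$ $A$-tame
sets. For $t=1$ this is \ref{witness}, so let $t\ge 2$.

Let $B_0$ be the set of all $v\in B$ with $\omega(N_A(v))=t$. By \ref{witness}, no such vertex belongs to an $A$-obstacle
included in $B$, and so $B_0$ is $A$-tame. Let $C$ be a component of $B\setminus B_0$, and let $A'$ be the set of vertices in $A$
with a neighbour in $C$. Choose $T\subseteq C$ minimal such that $T$ is connected and covers $A'$.

\Step{1}{$T$ is a clique.}
Suppose not, and choose $u,v\in T$ at maximum distance in $G|T$. They are nonadjacent, and neither is a cutvertex of $G|T$.
From the minimality of $T$, there are $y,z\in A'$ whose only neighbours in $T$ are $u,v$ respectively. Adding $y,z$ to a path of
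$G|T$ between $u,v$ gives either a hole of length at least five or a link of length at least four, a contradiction. This proves (1).

\medskip
For distinct $u,v\in T$, let $D(u,v)=N_A(u)\setminus N_A(v)$. Since no link has length three, $D(u,v)$ is complete to $D(v,u)$,
and so one of them has clique number at most $t/2$. Every tournament has a directed Hamilton path, and so we may number
$T=\{v_1\LL v_m\}$ such that $\omega(D(v_{i+1},v_i))\le t/2$ for $1\le i<m$. Here $m\le w$, by (1). Now $A'$ is the union of
$N_A(v_1)$ and the $m-1$ sets $D(v_{i+1},v_i)$; and $\omega(N_A(v_1))\le t-1$ since $v_1\notin B_0$. Every vertex of $C$ has a
neighbour in one of these $m$ sets. So by the inductive hypothesis, $C$ is the union of
$g(t-1)+(w-1)g(\lfloor t/2\rfloor)$ $A$-tame sets. The same is therefore true of $B\setminus B_0$, and adding $B_0$ gives at most
$g(t)$ sets. This proves \ref{shortcover}.\bbox

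\noindent{\bf Proof of \ref{short}.}\ \
Let $G$ be short-holed, with $\omega(G)\le w$, where $w\ge 2$, and let $C$ be a piece. Any link through $C$ with ends in $A(C)$
can be completed to a hole by a link through the earlier levels, and so it has length two. By \ref{shortcover} and \ref{pieces},
$V(G)$ is the union of at most $2w^{2\log_2w}\le 2^{3(\log_2w)^2}$ sets with clique number less than $w$. The result follows by
induction on the clique number. This proves \ref{short}.\bbox

\section{What remains}

If the bound $6^{t-1}$ in \ref{evencover} could be replaced by a polynomial in $\omega(G)$, the proof of \ref{main} would give
$\chi(G)\le 2^{O(\omega\log\omega)}$ for all graphs with no odd hole. We have proved such a statement only in the fractional
form \ref{randomtame}.

A bound of the form $2^{O(\omega)}$ seems to need something more. In the partition of $V(G)$ that we construct, no part includes
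a {\em maximal} clique with more than one vertex, whatever its size. Charbit, Penev, Thomass\'e and Trotignon~\cite{CPTT} showed
that partitions with this property may need arbitrarily many parts, even in perfect graphs. So any proof that a bounded number of
parts suffices, and in particular any proof of the Ho\`ang--McDiarmid conjecture, must make real use of the size of the cliques.

\end{document}
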